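\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\def\Mb{\overline{M}}
\def\Ms{\overline{\cal M}}
\def\Y{{\cal Y}}
\def\V{{\cal V}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\ord{{\rm ord}}
\def\Aut{{\rm Aut}\,}
\def\p{\partial}
\begin{document}

\title{On the Green--Griffiths--Lang conjecture for moduli spaces of Riemann surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Running title: On hyperbolicity of moduli spaces

\vskip0.3cm
\noindent Keywords: moduli of curves, Hurwitz spaces, entire curves, Kobayashi hyperbolicity

\vskip0.3cm
\noindent AMS subject classification: 32Q45, 14H10, 32G15

\vskip0.5cm
\noindent{\bf Abstract.}
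The coarse Deligne--Mumford moduli space $\Mb_g$ is studied for large $g$. We find a proper algebraic subset $Z\subset\Mb_g$ such that $\Mb_g$ is Kobayashi hyperbolic modulo $Z$ and every subvariety not contained in $Z$ is of general type. In particular, all entire curves, and all rational and elliptic curves, lie in $Z$. This proves the conjectures of Green--Griffiths and Lang for $\Mb_g$ when $g$ is sufficiently large. The proof uses a variational formula for pluricanonical area forms and a modular form which vanishes to high order at nodal curves and at curves with automorphisms. As a consequence we obtain a Picard theorem for families of branched coverings of the sphere.

\section{Introduction}

This paper is about the ways in which a Riemann surface of large genus, or a branched covering of the sphere by such a surface, can depend on a complex parameter.

In genus $0$ and $1$ a covering is given by a rational or an elliptic function with freely varying coefficients. In these two genera Kokotov and Korotkin \cite{KK} expressed the $G$-function of Hurwitz Frobenius manifolds through elementary functions and the Dedekind eta-function, and they asked for an analog in higher genus. Their tau-function was later computed in all genera \cite{KK2} and identified with a section of the Hodge bundle \cite{KKZ}. These formulas take the surface as given. Whether the surfaces themselves can be parametrized by functions meromorphic in the plane, even along a single curve, is a question about the moduli space $\Mb_g$. This projective variety is of general type for $g\geq24$ \cite{HM}, \cite{EH}. The conjectures of Green--Griffiths \cite{GG} and Lang \cite{Lang} therefore predict that one proper algebraic subset contains all nonconstant holomorphic images of $\C$ and all positive-dimensional subvarieties which are not of general type.

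We prove this for all sufficiently large $g$. We also show that $\Mb_g$ is Kobayashi hyperbolic modulo such a subset $Z$, and that a desingularization $\tilde Y$ of any $p$-dimensional subvariety $Y\not\subset Z$ satisfies
$${\rm vol}(K_{\tilde Y})\geq(8g)^{-p}\,\kappa^p\cdot Y ,$$
where $\kappa$ is the ample Mumford class. The statements concern the coarse space itself, with no level structure, so families with arbitrary degenerate fibres are allowed.

The hyperbolicity of the open moduli stack is classical (see \cite{Roy}). Compactified locally symmetric varieties were treated in \cite{Nadel} and \cite{Bru} by passing to high level, which forces ramification along the boundary. For $\Mb_g$ itself, being of general type excludes rational and elliptic curves through a very general point, and the genus of curves through such a point was recently bounded from below in \cite{CG}. Results of this kind leave a countable union of exceptional subvarieties and give no information on transcendental curves.

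Our starting point is the recent theorem of Bakker and Grushevsky \cite{BG} that the slope of $\Mb_g$ tends to zero. For a {\it stable} family over a compact curve, this theorem can be combined with the Bogomolov--Miyaoka--Yau inequality \cite{Bog}, \cite{Miy1} to bound the genus of the base from below. Two things are needed to go further.

The first is a substitute for that inequality over a disc. We obtain it from the observation that the maximum of two integrals, attached to a family of pluricanonical differentials, is essentially log-subharmonic. One half of this is Berndtsson's positivity theorem \cite{Ber}. The other half is an analytic form of Bogomolov's lemma on line subbundles of the cotangent bundle.

The second is a modular form which vanishes to high order along all curves with automorphisms. We find it by counting conditions, in the spirit of Tai \cite{Tai}, with the help of Mirzakhani's volume estimates \cite{Mir}.

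\section{Preliminaries}

\subsection{Tautological classes and volumes}

Line bundles and their sections are taken on the stacks $\Ms_{h,n}$; see \cite{ACG}. The class $\kappa$ is ample. The classes $\psi_i$ are nef, and so is the logarithmic dualizing sheaf on the universal curve. On $\Ms_g$ the Hodge class $\lambda$ is semiample, and
\begin{equation}\label{mum}
\kappa=12\lambda-\delta,\qquad \det\pi_*\omega^{m}=\binom m2\kappa+\lambda .
\end{equation}
We use three further results.

\medskip
{\bf (A)} (Bakker--Grushevsky \cite{BG}.) The slope of $\Ms_g$ tends to zero. Equivalently, for every $A$ and all large $g$, a positive multiple of $\kappa-A\delta$ is effective.

\medskip
{\bf (B)} (Mirzakhani \cite{Mir}.) Set $\upsilon_{h,n}=\int_{\Ms_{h,n}}\exp\kappa$ and $\chi=2h-2+n$. There are absolute positive constants $C,M,\alpha$ such that, for $\beta_i\geq0$,
\begin{equation}\label{mir1}
\int_{\Ms_{h,n}}\exp\Big(\kappa+\sum\beta_i\psi_i\Big)\leq C\exp\Big(\pi\sum\sqrt{\beta_i}\Big)\,\upsilon_{h,n},
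\end{equation}
\begin{equation}\label{mir2}
\upsilon_{h,n}\leq C^{n+1}(\chi+1)^M\alpha^\chi\,\chi!,\qquad
\upsilon_{g,0}\geq g^{-M}\alpha^{2g-2}(2g-2)! .
\end{equation}
Indeed, the Weil--Petersson class is $2\pi^2\kappa$, and the Weil--Petersson volumes satisfy $V_{h,n}(\ell)\leq e^{\sum\ell_i/2}V_{h,n}$ and $V_{h-1,n+4}\leq V_{h,n+2}$. For $n\leq3$ the volume $V_{h,n}$ equals $(4\pi^2)^\chi\chi!$ up to a fixed power of $\chi+1$.

\medskip
{\bf (C)} (Langer \cite{Lan}, Theorem 3.3.) Let $H$ be very ample on a normal projective variety of dimension $p$. Let $W$ be a torsion-free sheaf of rank $R$ whose subsheaves have slope at most $\mu H^p$, where $\mu\geq0$. Then
$$h^0(W)\leq R\,H^p\binom{\mu+\log R+p}{p}.$$

\subsection{Automorphisms of stable curves and local monodromy}

Let $\sigma$ be an automorphism of a stable curve $X$ of genus $g\geq3$. For an irreducible component $D$ set $\chi(D)=\deg\omega_X|_D$. It carries at most $3\chi(D)$ branches of nodes. We call $D$ {\it fixed} if $\sigma$ is the identity on it, and {\it moved} otherwise, and we set
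$$w=w(X,\sigma)=\sum_{D\ {\rm moved}}\chi(D).$$

Let $v$ be a $\sigma$-orbit of components. Denote by $\chi_v$ the sum of the $\chi(D)$ over $v$, and by $o_v$ the order of $\sigma$ on the union of their normalizations. The quotient of this union is a smooth connected curve of genus $h_v$ with $n_v$ {\it special points}. These are the $e_v$ images of branches of nodes, which we call {\it half-edges}, and the remaining branch points, of orders $r_i$. By the Riemann--Hurwitz formula,
$$\chi_v/o_v=2h_v-2+e_v+\sum(1-1/r_i).$$
A positive number of this form is at least $1/42$ and at least $e_v/6$. Hence
\begin{equation}\label{RH}
o_v\leq42\chi_v,\qquad o_v(2h_v+n_v)\leq170\chi_v,\qquad o_ve_v\leq6\chi_v .
\end{equation}

An {\it arc} is a holomorphic germ $f:(\C,0)\to\Mb_g$ whose generic point is a smooth curve without automorphisms. After a base change $t=s^r$ it lifts to the Kuranishi space of $X=f(0)$. We get a stable family with an action of ${\mathbb Z}/r$, whose generator acts on the base by $s\mapsto e^{2\pi i/r}s$ and on $X$ by an automorphism $\sigma$. Near each node the family has an equation $xy=s^l$. We set
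$$w(f)=w(X,\sigma),\qquad\delta(f)=\frac1r\sum_{\rm nodes}l,\qquad \ord_f=\frac1r\,\ord_s .$$
The arc is {\it regular} if $X$ is smooth and $\sigma=1$. Otherwise it is {\it singular}, and then $w+\delta\geq1$.

At a node lying on a fixed component we can take $x$ invariant and $y$ an eigenfunction. If the second branch is also fixed, then $r$ divides $l$. If it lies on a moved orbit $v$, then $e^{2\pi il/r}$ has order $o_v$. Distinct nodes of the latter kind give distinct half-edges. So (\ref{RH}) shows that for these nodes
\begin{equation}\label{bd}
r/l\leq o_v,\qquad\sum_{\rm nodes}o_v\leq6w .
\end{equation}

\section{A modular form vanishing at curves with automorphisms}

The aim of this section is the following strengthening of (A).

\begin{proposition}\label{form}
For every $A>0$ and all sufficiently large $g$ there are $k>0$ and a nonzero $F\in H^0(\Ms_g,\kappa^k)$ such that for every arc $f$
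\begin{equation}\label{van}
\ord_fF\geq Ak\,\big(w(f)+\delta(f)\big).
\end{equation}
\end{proposition}

In this section $C$ denotes constants which depend only on $A$.

\subsection{Sectors and their weights}

A {\it sector} $\Y$ is a connected component of the stack of pairs $(X,\sigma)$ with $\sigma\neq1$. It is smooth and proper, and its map to $\Ms_g$ is finite and unramified. The number $w$ is constant on $\Y$. Indeed, if $\sigma$ is the identity near a smooth point of one fibre, then by linearization it is the identity near that point on the neighboring fibres.

Choose coordinates on the Kuranishi space with $z\circ\sigma=e^{2\pi i\theta}z$, $0\leq\theta<1$, and call $\theta$ the {\it weight} of $z$. The coordinates of nonzero weight cut out $\Y$. Let ${\cal I}_u$ be the ideal generated by the monomials of weight at least $u$. It does not depend on the coordinates, since an eigenfunction of weight $\theta$ contains only monomials of weight $\theta,\theta+1,\dots$. For an arc with monodromy $(X,\sigma)\in\Y$ we have $\ord_fz\geq\theta$. Hence
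\begin{equation}\label{ideal}
F\in{\cal I}_u\quad\Longrightarrow\quad\ord_fF\geq u .
\end{equation}

From now on $(X,\sigma)$ is a generic point of $\Y$. An orbit of nodes whose stabilizer acts trivially on the smoothing parameter can be smoothed equivariantly, so $X$ has no such orbit. In particular, every node has a branch on a moved component. Thus $X$ has at most $3w$ nodes and at most $3w$ fixed components. The dimension of $\Y$ is $p=\sum p_v$, where $p_v=3h_v-3+n_v$.

The cotangent bundle of $\Ms_g$ along $\Y$ has a {\it nodal} subbundle, spanned by the smoothing parameters of the nodes of $X$. The quotient, which we call {\it interior}, is the sum of the cotangent bundles of the moduli spaces of the pointed components. The conormal bundle of $\Y$ is the part of nonzero weight.

For a half-edge $e$ let $r_e$ be its ramification order and $\bar e$ the opposite half-edge (possibly $\bar e=e$). By (\ref{RH}), $\sum r_e\leq9w$.

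\begin{lemma}\label{L1}
The nonzero interior weights belonging to an orbit $v$ are at least $1/o_v$. The nodal weights belonging to $\{e,\bar e\}$, where $e\in v$, are at least $1/(o_vr_{\bar e})$. The product of $\theta^{-1}$ over all nonzero weights, taken with multiplicities, is at most $C^w$.
\end{lemma}
{\bf Proof.} The interior weights of $v$ are multiples of $1/o_v$. The eigenvectors are sections of $\omega^2$ on the components of $v$. The ratio of two eigenvectors of equal weight is a function of degree at most $2\chi_v/o_v$ on the quotient curve. So each weight has multiplicity at most $2\chi_v/o_v+1\leq44\chi_v/o_v$. Since $o^o/o!\leq e^o$, a moved orbit contributes at most $e^{44\chi_v}$ to the product. A fixed component contributes nothing.

Consider an orbit of $J$ nodes. The automorphism $\sigma^J$ acts on the smoothing parameter by $e^{2\pi i\vartheta}\neq1$, where $0<\vartheta<1$, and the weights are $(\vartheta+j)/J$, $0\leq j<J$. If $\bar e\neq e$, then $Jr_e=o_v$ and $\vartheta\geq1/(r_er_{\bar e})$. If $\bar e=e$, then $2Jr_e=o_v$ and $\vartheta\geq1/r_e$. This gives the lower bound. The contribution to the product is at most $Je^Jr_er_{\bar e}$, and it remains to use $\sum J\leq3w$ and $\sum r_e\leq9w$. $\square$

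\subsection{The number of conditions imposed by one sector}

Let $\nu$ be the number of orbits $v$. Ordering these orbits, and the special points of each quotient, defines a covering of an open part of $\Y$ of degree $\nu!\prod n_v!$. Each component of this covering maps generically finitely onto a product $\prod\Ms_{h_v,n_v}$. Let ${\mathfrak m}(\Y)$ be the sum of the degrees of these maps divided by $\nu!\prod n_v!$, and set
$${\cal S}(\Y)=|\Aut X|\;{\mathfrak m}(\Y)\prod_v\upsilon_{h_v,n_v}.$$

\begin{lemma}\label{L2}
For large $k$, the requirement $F\in{\cal I}_{Akw}$ along $\Y$ imposes at most $C^w{\cal S}(\Y)\,k^{3g-3}$ linear conditions on $H^0(\Ms_g,\kappa^k)$.
\end{lemma}
{\bf Proof.} The successive quotients of the ideals ${\cal I}_u$ are sums of products of symmetric powers of the conormal eigenbundles. We filter them further by their nodal and interior parts.

Let $\Y'\to\Y$ be the connected Galois covering on which the orbits $\epsilon$ of nodes are labelled. Its group $G$ acts faithfully on the labels. On $\Y'$ the nodal part is a sum of eigenlines. Those belonging to $\epsilon$ are numerically equivalent to the sum $L_\epsilon$ of the cotangent classes at the two branches. The graded pieces on $\Y'$ are thus
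$$W_{a,b}=\kappa^k\otimes(\mbox{nodal monomial with exponents }a)\otimes\bigotimes_\theta{\rm Sym}^{b_\theta}N^{\rm int}_\theta ,$$
of total weight less than $Akw$, where $N^{\rm int}_\theta$ is the interior eigenbundle of weight $\theta\neq0$. If $d=3g-3-p$, then by Lemma \ref{L1}
\begin{equation}\label{rank}
\sum{\rm rk}\,W_{a,b}=(1+o(1))\frac{(Akw)^d}{d!\prod\theta}\leq C^wk^d .
\end{equation}
The group $G$ permutes the vectors $a$, and it acts freely on those with distinct entries. The other vectors account for a total rank $O(k^{d-1})$. It therefore suffices to prove that
\begin{equation}\label{goal}
|G|^{-1}h^0(\Y',W_{a,b})\leq C^w{\cal S}(\Y)\,k^p\,{\rm rk}\,W_{a,b}.
\end{equation}

Let $a_\epsilon$ be the sum of the exponents belonging to $\epsilon$, and let $\beta_\epsilon=\lceil a_\epsilon/k\rceil$. We use the ample class $H=\kappa+\sum\beta_\epsilon L_\epsilon$ on $\Y'$. Only finitely many such classes occur as $k$ varies.

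Slopes and degrees can be computed on a projective variety, generically finite over $\Y'$, over which all components and special points are labelled and the quotient maps extend to admissible coverings. Denote by bars the classes pulled back from the factors $\Ms_{h_v,n_v}$. By the Riemann--Hurwitz formula, the sum $\kappa_v$ of the classes $\kappa_D$ over $D\in v$, and the cotangent class at a branch over $e$, are
$$\kappa_v=o_v\Big(\bar\kappa_v-\sum_i\bar\psi_i/r_i^2\Big),\qquad\psi_e=\bar\psi_e/r_e .$$
So $H=\sum H_v$, where $H_v$ is nef and comes from the factor $v$, and $H_v-\kappa_v$ is nef.

We first estimate the degree. The class $o_v\big(\bar\kappa_v+\sum_{e\in v}2\beta_\epsilon\bar\psi_e/o_v\big)-H_v$ is nef, where $\epsilon=\{e,\bar e\}$. Let $u_\epsilon$ be the weight of the part of the monomial belonging to $\epsilon$. By Lemma \ref{L1}, $a_\epsilon/o_v\leq r_{\bar e}u_\epsilon$. Since $\sum u_\epsilon<Akw$ and $\sum r_e\leq9w$, the Cauchy--Schwarz inequality gives $\sum_e\sqrt{\beta_\epsilon/o_v}\leq Cw$. Also $\prod o_v^{p_v}\leq C^w$ by (\ref{RH}). Now (\ref{mir1}) yields
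\begin{equation}\label{deg}
\frac1{|G|}\int_{\Y'}\frac{H^p}{p!}\leq C^w\,{\mathfrak m}(\Y)\prod_v\upsilon_{h_v,n_v}.
\end{equation}

Next we estimate the slopes, assuming $p>0$. Let $V_D$ be the direct image of $\omega^2$ from the family of components $D$. Let $W$ be a subsheaf of rank $R$ in $V_{D_1}\otimes\dots\otimes V_{D_j}$. Take the fibre product of $R$ copies of each of the families $D_1,\dots,D_j$. Evaluation at the resulting points maps $W$ generically isomorphically to the sum of the $R$ line bundles $\bigotimes_i\omega_{i,l}^2$, $1\leq l\leq R$. So $2\sum\omega_{i,l}-c_1(W)$ is effective. Intersecting it with the product of nef classes $H^{p-1}\prod\omega_{i,l}$, we get
$$\frac{c_1(W)\cdot H^{p-1}}R\leq\sum_{i=1}^j\frac{2\,\kappa_{D_i}\cdot H^{p-1}}{\chi(D_i)} .$$
For $D\in v$ we have, by (\ref{RH}),
$$\frac{\kappa_D\cdot H^{p-1}}{\chi(D)}\leq\frac{H_v\cdot H^{p-1}}{\chi_v}=\frac{p_v}{p\,\chi_v}H^p\leq\frac{C}{p\,o_v}H^p .$$
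The interior factor of $W_{a,b}$ injects into a sum of such tensor products. If one of them has $j_v$ factors from the orbit $v$, then $\sum j_v/o_v\leq Akw$ by Lemma \ref{L1}. The remaining factor of $W_{a,b}$ is a line bundle of degree at most $kH^p$. Thus all subsheaves of $W_{a,b}$ have slope at most $k(1+Cw/p)H^p$.

Apply (C), with a very ample multiple of $H$, to the direct image of $W_{a,b}$ on the coarse space of $\Y'$. The rank grows polynomially in $k$. Degrees on the coarse space exceed those on the stack by a factor of at most $|\Aut X|$. Therefore
$$h^0(\Y',W_{a,b})\leq(1+o(1))\,{\rm rk}\,W_{a,b}\;k^pe^{Cw}\,|\Aut X|\int_{\Y'}\frac{H^p}{p!},$$
and this is also clear for $p=0$. Together with (\ref{deg}) it proves (\ref{goal}). $\square$

\subsection{Summation over the sectors}

\begin{lemma}\label{L3}
The sum of ${\cal S}(\Y)$ over all sectors with a given $w$ is at most $C^wg^{2M+3-w/4}\,\upsilon_{g,0}$.
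\end{lemma}
{\bf Proof.} Each pointed component $D$ has at most $42\chi(D)$ automorphisms preserving its set of marked points. Fixing the components one at a time along a spanning tree of the dual graph, we find
$$|\Aut X|\leq2g\prod_D42\chi(D)\leq2g\,C^w\prod_{v\ {\rm fixed}}\chi_v .$$

To bound the degrees in ${\mathfrak m}(\Y)$, we reconstruct $(X,\sigma)$ from generic pointed quotient curves. An orbit $v$ is a ${\mathbb Z}/o_v$-covering of its quotient, so there are at most $o_v^{2h_v+n_v}$ choices for it. Two orbits of $J$ branches can be glued equivariantly in at most $J$ ways. By (\ref{RH}) these choices, together with the choice of the half-edges among the special points, give a factor $C^w$. It remains to choose the involution $e\mapsto\bar e$.

Divide the orbits into three classes:
\begin{itemize}
\item fixed components of positive genus, with $a_+$ half-edges and $\sum\chi_v=\chi_+$;
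\item $\nu_0$ fixed rational components, with $a_0$ half-edges and $\sum\chi_v=\chi_0=a_0-2\nu_0$;
\item $\nu_1$ moved orbits, with $a_1$ pairs $e\neq\bar e$ among their own half-edges.
\end{itemize}
The numbers $a_+,a_0,a_1,\chi_0,\nu_0,\nu_1$ are at most $3w$. We may fix them at the cost of another factor $C^w$. Every half-edge of a fixed component is paired with a moved one, so there are at most $C^wa_+!\,w^{a_0+a_1}$ involutions. The sum over ordered orbits, with its factor $1/\nu!$, now splits into a sum over the first class and a sum over the other two.

In the first class write $\chi_v=n_v+c_v$, where $n_v\geq1$ and $c_v\geq0$, and set $c=\sum c_v=\chi_+-a_+$. A product of two multinomial coefficients is at most the multinomial coefficient of the sums. Hence
$$\frac{a_+!}{\prod n_v!}\prod\chi_v!\leq\chi_+!\,\frac{\prod c_v!}{c!}.$$
Since $\binom ci\geq2^i$ for $i\leq c/2$, induction on $j$ gives
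$$\sum_{c_1+\dots+c_j=c}\ \prod(c_i+1)^{M+1}c_i!\leq C^j(c+1)^{M+1}c! .$$
There are at most $2^{a_+}$ choices for the $n_v$. So, by (\ref{mir2}), the sum of $a_+!\prod\chi_v\upsilon_{h_v,n_v}/n_v!$ over the first class is at most
\begin{equation}\label{big}
C^wg^{M+1}\alpha^{\chi_+}\chi_+! .
\end{equation}

In the other two classes $\sum\chi_v\leq4w$, so there are at most $C^w$ choices for the numbers $\chi_v,o_v,h_v,n_v$. By (\ref{mir2}) and (\ref{RH}), $\chi_v\upsilon_{h_v,n_v}/n_v!\leq C^{\chi_v}(2h_v)!$. Also $1/(\nu_0+\nu_1)!\leq e^ww^{-\nu_0-\nu_1}$. Together with the factor $w^{a_0+a_1}$, these classes therefore contribute at most $C^ww^E$, where
$$E=\sum_{v\ {\rm moved}}2h_v+a_0+a_1-\nu_0-\nu_1=\chi_0+\nu_0+a_1+\sum_{v\ {\rm moved}}(2h_v-1).$$
Since $\nu_0\leq a_0/3$, we have $\nu_0+a_1\leq\frac12\sum_{v\ {\rm moved}}e_v$.

We claim that $2h_v-1+e_v/2\leq\frac34\chi_v$ for a moved orbit with $e_v\geq1$. If $h_v=0$, this follows from $\chi_v\geq e_v-2$. If $h_v\geq1$, it follows from $\chi_v\geq2(2h_v-2+e_v)$. When $e_v=0$ the curve $X$ is smooth, and $2h_v-1\leq w/2+1$. In all cases
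$$E\leq\chi_0+3w/4+1 .$$

Finally, $w<2g$ and $\chi_+=2g-2-w-\chi_0$. Hence $w^E\leq C^wg^{\chi_0+3w/4+1}$ and
$$\alpha^{\chi_+}\chi_+!\leq C^wg^{-w-\chi_0}\alpha^{2g-2}(2g-2)! .$$
Multiplying these estimates by the remaining factors in (\ref{big}) and by $2g$, and using the lower bound in (\ref{mir2}), we get the lemma. $\square$

\medskip
\noindent{\bf Proof of Proposition \ref{form}.} Set $w_0=8(2M+3)$; this is an absolute constant. We have $h^0(\kappa^k)\sim\upsilon_{g,0}k^{3g-3}$, and $\sum_{w>w_0}C^wg^{-w/8}<1/2$ for large $g$. Apply Lemmas \ref{L2} and \ref{L3} with $2A$ in place of $A$. By (\ref{ideal}), for large divisible $k$ there is a nonzero section $F_1$ of $\kappa^k$ with $\ord_fF_1\geq2Akw(f)$ whenever $w(f)>w_0$.

If $0<w(f)\leq w_0<2g-2$, some node joins a fixed and a moved component. Then (\ref{bd}) gives $\delta(f)\geq1/(6w_0)$, so $w(f)\leq6w_0^2\delta(f)$. By (A) there is a nonzero section $F_2$ of $\kappa^k$ vanishing to order at least $2A(1+6w_0^2)k$ along the boundary. The section $F=F_1F_2$ of $\kappa^{2k}$ has the required property. $\square$

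\section{Pluricanonical area forms in a family}

\subsection{A variational formula}

Let $\pi:{\cal X}\to B$ be a holomorphic family of smooth curves of genus $g$ over a plane domain with coordinate $t$. Fix $m\geq2$, and let $\varphi_1,\varphi_2,\dots$ be finitely many holomorphic sections of $\pi_*\omega^m$, not all zero. They define an area form
$$\rho=\Big(\sum|\varphi_j|^2\Big)^{1/m}$$
on each fibre. For $\xi\in H^1(X_t,T_{X_t})$ set
$$U(t)=\int_{X_t}\rho,\qquad Q(\xi)=\inf_\mu\int_{X_t}|\mu|^2\rho ,$$
where $\mu$ runs over the smooth Beltrami differentials representing $\xi$. Thus $Q$ is a nonnegative Hermitian form, and $Q(\xi)\leq\|\xi\|_T^2\,U$, where $\|\cdot\|_T$ is the Teichm\"uller norm. We write $\p_t$ also for the Kodaira--Spencer class of this vector field. The function $-\infty$ is counted as subharmonic.

\begin{lemma}\label{L4}
For every holomorphic section $\xi$ of $R^1\pi_*T_{{\cal X}/B}$ the function $\log Q(\xi)$ is subharmonic. For every $\varepsilon>0$ the function
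\begin{equation}\label{max}
\log\max\big(Q(\p_t),\,\varepsilon U\big)+\varepsilon|t|^2
\end{equation}
is subharmonic.
\end{lemma}
{\bf Proof.} The statements are local. Add to the $\varphi_j$ a small multiple of a frame of $\pi_*\omega^m$. As this multiple tends to zero, $U$ and $Q$ decrease to their original values; for $Q$ one interchanges two infima. So we may assume that $\rho=e^\phi\,i\,dz\wedge d\bar z$, with $\phi$ smooth and plurisubharmonic on the total space.

Then $Q$ is dual to the form $\int|q|^2/\rho$ on quadratic differentials. Berndtsson's theorem (\cite{Ber}, Theorem 1.2) says that this $L^2$-metric on $\pi_*(\omega\otimes L)$ has nonnegative curvature when $L$ does; here $L=\omega$ has the metric $e^{-\phi}$. This proves the first statement.

Let $\eta=\p_t+a\p_z$ be any smooth lift of $\p_t$. Its Beltrami differential is $\mu=a_{\bar z}$, and on a given fibre every representative of $\p_t$ arises in this way. The expression $P=\eta\phi+a_z$ is a globally defined function, and for any function $\Phi$
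$$\p_t\int\Phi\rho=\int(\eta\Phi+P\Phi)\rho .$$
Put $b=\bar\eta a$. Then $b\p_z$ is a globally defined vertical field, and $b_z=\bar\eta(a_z)+|\mu|^2$. Hence
$$\bar\eta P=\p\bar\p\phi(\eta,\bar\eta)+(b\phi_z+b_z)-|\mu|^2 .$$
The middle term is a divergence, so its integral against $\rho$ vanishes. We obtain
\begin{equation}\label{var}
U_t=\int P\rho,\qquad U_{t\bar t}=\int\Big(|P|^2+\p\bar\p\phi(\eta,\bar\eta)-|\mu|^2\Big)\rho .
\end{equation}
By the Cauchy--Schwarz inequality, $(\log U)_{t\bar t}\geq-Q(\p_t)/U$. So (\ref{max}) is subharmonic on the open set where $Q(\p_t)<\varepsilon U$. At any other point it equals its subharmonic minorant $\log Q(\p_t)+\varepsilon|t|^2$, and the sub-mean inequality holds there too. $\square$

\subsection{Behavior at a singular fibre}

From now on $m=g$. The bundle $\V=\pi_*\omega^m$ on $\Ms_g$ has rank $R=(2m-1)(g-1)\leq2mg=2m^2$.

\begin{lemma}\label{L5}
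Let $f$ be a singular arc. The bundle $f^*\V$ on the punctured disc has an extension $\Lambda$ over $t=0$ with the following properties.
\begin{itemize}
\item The determinant of a frame of $\Lambda$, as a section of $\det\V$, has order at most $10m^2(w(f)+\delta(f))$ along $f$.
\item If the $\varphi_j$ are holomorphic sections of $\Lambda$, then $Q(\p_t)=O(1)$ and $U=O(\log(1/|t|))$ as $t\to0$.
\end{itemize}
\end{lemma}
{\bf Proof.} Take the stable model over the disc $s=t^{1/r}$, with $r$ even. At each node $xy=s^l$ with two fixed branches, insert a rational component with coordinate $x/s^{r/2}$. There are at most $\delta=\delta(f)$ such nodes. The new family is semistable, it has the same pluricanonical sections, and $\chi(D)=0$ for an inserted component. Let $\Gamma$ be the union of the moved and the inserted components. Every node now has at most one branch outside $\Gamma$.

Let $\Lambda_s$ be the module of sections of $\omega^m$ which vanish to order at least $mr$ along each component of $\Gamma$. Let $\Lambda$ be its invariant part.

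For a node $xy=s^l$ with exactly one branch on $\Gamma$, put $\ell=\lceil r/l\rceil$. We have $\ell\leq2$ on an inserted component, and (\ref{bd}) applies on the moved ones. For each $D\subset\Gamma$ choose sections of the family through
$$n_D=m\chi(D)+m\sum\ell+1$$
distinct smooth points of $D$, where the sum is over such nodes on $D$. Then
$$\sum n_D\leq m(w+6w+4\delta)+w+\delta\leq8m(w+\delta).$$

Suppose that $\varphi$ vanishes modulo $s^{mr}$ along all these sections. We claim that $\varphi\in\Lambda_s$. Otherwise let $j<mr$ be its least order along the components of $\Gamma$, attained on $D$. The restriction of $\varphi/s^j$ to $D$ is a nonzero meromorphic section of $\omega^m|_D$. It is regular at the nodes with both branches on $\Gamma$, and at the other nodes it has poles of order at most $\lceil j/l\rceil\leq m\ell$. So it cannot vanish at $n_D$ smooth points, and the claim follows.

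Thus $\Lambda_s$ has colength at most $8m^2r(w+\delta)$. The submodule generated by $\Lambda$ contains $s^r\Lambda_s$, which adds at most $rR$ to the colength. Dividing by $r$ and using $w+\delta\geq1$, we get the first property.

For the second property we glue holomorphic local lifts of $\p_t$, using a partition of unity which is constant near the nodes. At points of a fixed component, including its nodes, choose an invariant coordinate $x$ along that component and take the lift annihilating $x$. Near a smooth point two such coordinates are related by a holomorphic function of $x$ and $t$. So the corresponding lifts differ by a bounded vertical field. At the other points take $t^{-1}$ times a holomorphic lift of $t\p_t=s\p_s/r$. All the lifts are $O(1/|t|)$.

The resulting $\mu$ vanishes near the nodes. It is bounded near the fixed components, and it is $O(1/|t|)$ near $\Gamma$. On its support $\rho=O(1)$, and $\rho=O(|t|^2)$ near $\Gamma$. Hence $Q(\p_t)=O(1)$. Near a node $\rho=O(|dx/x|^2)$, which gives the bound for $U$. $\square$

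\medskip
A subharmonic function on a punctured disc which is bounded above by $o(\log(1/|t|))$ extends subharmonically to the center. So for sections of $\Lambda$ the functions $\log Q(\p_t)$ and (\ref{max}) remain subharmonic across singular fibres.

\section{Hyperbolicity of $\Mb_g$}

Let $g_0$ be such that Proposition \ref{form} holds with $A=120$ for all $g\geq g_0$. Fix such a $g$ and the corresponding form $F$. Replacing $F$ by a power, we assume that $\kappa^k$ embeds $\Mb_g$ in a projective space. Let $Z\subset\Mb_g$ be the union of the zero set of $F$, the boundary and the locus of curves with automorphisms. It is a proper algebraic subset.

Let $f$ be a holomorphic map from a connected Riemann surface to $\Mb_g$, with image not contained in $Z$. It defines an arc at every point. The singular arcs form a discrete set $\Sigma$, and outside $\Sigma$ we have a family of smooth curves. Lemma \ref{L5} extends $f^*\V$ to a vector bundle $\Lambda$ on the whole surface.

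\subsection{Holomorphic discs}

\begin{theorem}\label{T1}
Let $g\geq g_0$. For every compact set $K\subset\Mb_g\setminus Z$ there is a constant $C_K$ such that every holomorphic map $f:\D\to\Mb_g$ of the unit disc with $f(0)\in K$ satisfies $\|f'(0)\|\leq C_K$ in the Fubini--Study metric. Consequently, $\Mb_g$ is Kobayashi hyperbolic modulo $Z$, and every nonconstant holomorphic map $\C\to\Mb_g$ takes its values in $Z$.
\end{theorem}
{\bf Proof.} Here $C$ denotes constants depending only on $g$, $F$ and $K$. Give $\kappa$ the Fubini--Study metric, with curvature form $\Omega\geq0$, and normalize $F$ by $\|F\|\leq1$. Fix smooth metrics on $\V$ and on the dualizing sheaf of the universal curve. For $1/2\leq r<1$ set
$$T(r)=\int_{|t|<r}\log\frac{r^2}{|t|^2}\,f^*\Omega,\qquad
N(r)=\sum_{t\in\Sigma,\,|t|<r}(w+\delta)(t)\log\frac{r^2}{|t|^2}.$$
Denote by $\langle\cdot\rangle_r$ the mean over the circle $|t|=r$. Jensen's formula for $F$ and (\ref{van}) give
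\begin{equation}\label{J1}
120k\,N(r)+\big\langle\log\|F\|^{-2}\big\rangle_r\leq kT(r)+C .
\end{equation}

Assume that the circle $|t|=r$ avoids $\Sigma$. By the factorization theorem for positive matrix functions \cite{WM}, the bundle $\Lambda$ has a holomorphic frame $\varphi_1,\dots,\varphi_R$ on $|t|<r$ which extends continuously to the circle and is orthonormal there. Apply Jensen's formula to its determinant. Using (\ref{mum}), the semiampleness of $\lambda$, Lemma \ref{L5} and (\ref{J1}), we get
$$\log\|\varphi_1\wedge\dots\wedge\varphi_R(0)\|^2\geq\binom m2T(r)-10m^2N(r)-C\geq\frac{m^2}4T(r)-C .$$
By Hadamard's inequality, $\log\|\varphi_j(0)\|^2\geq m^2T(r)/(4R)-C$ for some $j$. So the area form defined by this frame satisfies $\log U(0)\geq T(r)/(8g)-C$. The sub-mean inequality for (\ref{max}) with $\varepsilon=1$ now gives
\begin{equation}\label{J2}
\frac{T(r)}{8g}\leq C+\langle\log U\rangle_r+\big\langle\log^+\|\p_t\|_T^2\big\rangle_r .
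\end{equation}

We estimate the two means. On the circle the $\varphi_j$ have norm one. A neck $xy=q$ has area $O(\log(1/|q|))$ for the form $|dx/x|^2$, and $F$ vanishes on the boundary of $\Ms_g$. Hence $U\leq C\log(e/\|F\|)$ on the circle. By (\ref{J1}) and the concavity of the logarithm,
$$\langle\log U\rangle_r\leq\log(T(r)+2)+C .$$

A disc in $\D\setminus\Sigma$ lifts to the Teichm\"uller space. By Royden's theorem \cite{Roy},
$$\|\p_t\|_T\leq1/{\rm dist}(t,\Sigma\cup\p\D).$$
Let $r<r'<1$. By (\ref{J1}), the set $\Sigma$ has at most $C(T(r')+2)/(r'-r)$ points in the disc $|t|\leq(r+r')/2$. The means $\langle|t-t_0|^{-1/2}\rangle_r$ are bounded uniformly in $t_0$. Therefore
$$\big\langle\|\p_t\|_T^{1/2}\big\rangle_r\leq C\,\frac{T(r')+2}{r'-r}.$$
Using concavity again, we deduce from (\ref{J2}) that
$$T(r)\leq C+C\log\frac{T(r')+2}{r'-r}.$$
By continuity this holds for all $1/2\leq r<r'<1$.

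Take $r_j=3/4-2^{-j-2}$, $j\geq0$. Then $T(r_j)\leq\frac12T(r_{j+1})+C(j+1)$. Since $T(3/4)$ is finite, iteration gives $T(1/2)\leq C$.

Write $f=[f_0:f_1:\dots]$ on $|t|\leq1/2$, where the $f_i$ have no common zero and $\sum|f_i|^2=1$ on the boundary circle. Then $\sum|f_i|^2\leq1$ inside, and $\sum|f_i(0)|^2=e^{-kT(1/2)}$. The Cauchy estimates bound $\|f'(0)\|$.

Finally, let $x\notin Z$, and let $K$ be a small closed Fubini--Study ball around $x$. Over $K$, every holomorphic disc expands Poincar\'e lengths by a bounded factor. So $x$ has positive Kobayashi distance from every other point, which is what hyperbolicity modulo $Z$ means. The statement about maps from $\C$ follows. $\square$

\subsection{Algebraic subvarieties}

\begin{theorem}\label{T2}
Let $g\geq g_0$, and let $Y\subset\Mb_g$ be an irreducible subvariety of dimension $p>0$ not contained in $Z$. Then a desingularization $\tilde Y$ is of general type, and
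$${\rm vol}(K_{\tilde Y})\geq(8g)^{-p}\,\kappa^p\cdot Y .$$
In particular, a curve $Y\not\subset Z$ of geometric genus $b$ satisfies $\kappa\cdot Y\leq8g(2b-2)$.
\end{theorem}
{\bf Proof.} By Theorem \ref{T1}, $Y$ is not uniruled. Let $Y'$ be any normal projective birational model of $Y$. Let $B$ be a general complete intersection curve of high multiples of an ample divisor on $Y'$; for $p=1$ take $B=Y'$. Then $B$ lies in the open set where $Y'$ is smooth and the map to $\Mb_g$ is defined. It meets the preimage of $Z$ transversally at smooth points. We first prove that
\begin{equation}\label{KB}
K_{Y'}\cdot B\geq\tau,\qquad\mbox{where }\ \tau=\frac{\kappa\cdot B}{8g}>0 .
\end{equation}

Fix a positive area form $\varpi$ of total mass one on $B$, and write $dd^c=\frac i{2\pi}\p\bar\p$. By the Narasimhan--Seshadri theorem \cite{NS}, a stable bundle of slope $\mu$ on $B$ has a projectively flat metric with the following property. Locally there are orthogonal holomorphic frames whose vectors all have squared norm $e^{-\psi}$, where $dd^c\psi=\mu\varpi$.

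By (\ref{mum}), (\ref{van}) and Lemma \ref{L5}, $\deg\Lambda\geq m^2\kappa\cdot B/4$. So $\Lambda$ contains a stable subbundle of slope at least $m\tau$. Define $U$ and $Q$ locally by such frames of this subbundle. Then $\hat U=e^{\psi/m}U$ and $\hat Q=e^{\psi/m}Q$ do not depend on the frame.

Regard $\hat Q$ as a form on $T_{Y'}|_B$ through the Kodaira--Spencer map. For a local holomorphic section $\xi$ of this bundle, Lemma \ref{L4} gives
\begin{equation}\label{curv}
dd^c\log\hat Q(\xi)\geq\tau\varpi ,
\end{equation}
unless $\hat Q(\xi)\equiv0$. This holds across the preimage of $Z$ as well. Indeed, choose coordinates $(t,y)$ in which $B$ is $y=0$ and this preimage is $t=0$. Then $Q(\p_t)$ is bounded by Lemma \ref{L5}. The norms $\|\p_{y_i}\|_T$ are bounded by Royden's theorem, so $Q(\p_{y_i})=O(\log(1/|t|))$.

Refine the Harder--Narasimhan filtration of $T_{Y'}|_B$ to one with stable quotients. Suppose that all of them have slope greater than $-\tau$. Let $W$ be the first step, with local frames $\xi_i$ and weights $\psi_W$ as above. The function $u=\log\big(e^{\psi_W}\sum\hat Q(\xi_i)\big)$ is globally defined. By (\ref{curv}), either $u\equiv-\infty$ or $dd^cu\geq(\tau+\mu(W))\varpi>0$. The latter is impossible on a compact curve. So $\hat Q$ vanishes on $W$ and descends to the quotient. Repeating the argument, we get $\hat Q\equiv0$.

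In particular $Q(\p_t)\equiv0$. Letting $\varepsilon\to0$ in (\ref{max}), we see that $\log U$ is subharmonic. Then $dd^c\log\hat U\geq\tau\varpi$ on $B$, which is again impossible.

Thus the last quotient of the filtration has slope at most $-\tau$, and $\Omega^1_{Y'}|_B$ has a subbundle of degree at least $\tau$. Since $Y'$ is not uniruled, $\Omega^1_{Y'}|_B$ is nef by Miyaoka's theorem \cite{Miy2}. So the quotient by this subbundle has nonnegative degree, and (\ref{KB}) follows.

By \cite{BDPP}, $K_{\tilde Y}$ is pseudoeffective. The class $\kappa$ is semiample and big on $\tilde Y$. By \cite{BCHM}, for rational $\varepsilon>0$ the big class $K_{\tilde Y}+\varepsilon\kappa$ has a log canonical model $Y'$, on which it becomes an ample class $H$ with $H^p={\rm vol}(K_{\tilde Y}+\varepsilon\kappa)$. Apply (\ref{KB}) to $Y'$ and $H$, and then the Khovanskii--Teissier inequality on a common resolution:
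$$H^p\geq K_{Y'}\cdot H^{p-1}\geq\frac{\kappa\cdot H^{p-1}}{8g}\geq\frac1{8g}\,(\kappa^p\cdot Y)^{1/p}\,(H^p)^{(p-1)/p}.$$
Hence $H^p\geq(8g)^{-p}\kappa^p\cdot Y$. It remains to let $\varepsilon\to0$ and use the continuity of the volume. $\square$

\subsection{Example: linear systems on surfaces}

\begin{corollary}
Let $g\geq g_0$, and let $X$ be a curve of genus $g$ whose class is not in $Z$. For any embedding of $X$ in a smooth projective surface, all smooth members of the linear system $|X|$ are isomorphic to $X$.
\end{corollary}
{\bf Proof.} The pencil joining $X$ to another smooth member defines a map ${\mathbb P}^1\to\Mb_g$ whose image is not contained in $Z$. By Theorem \ref{T1} this map is constant. $\square$

\section{Some remarks on Hurwitz spaces}

Let $H_{g,N}(k_1,\dots,k_l)$ be the Hurwitz space considered in \cite{KK}. Its points are coverings of ${\mathbb P}^1$ of degree $N$ and genus $g$, with poles of orders $k_1,\dots,k_l$ and distinct simple finite critical values $u_1,\dots,u_n$. These values are the canonical coordinates of the corresponding Frobenius manifold.

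\begin{corollary}\label{Hur}
Let $g\geq g_0$, and let $\Sigma\subset\C$ be a closed discrete set. Consider a holomorphic map $\C\setminus\Sigma\to H_{g,N}(k_1,\dots,k_l)$ such that the elementary symmetric functions of $u_1(t),\dots,u_n(t)$ are meromorphic in $\C$. If one of the covering surfaces is not in $Z$, then all of them are isomorphic.
\end{corollary}
{\bf Proof.} The critical values define a finite algebraic covering from the Hurwitz space to an open subset of ${\rm Sym}^n{\mathbb P}^1={\mathbb P}^n$. Let $\overline H$ be the normalization of ${\mathbb P}^n$ in this covering. The map to ${\mathbb P}^n$ extends over $\Sigma$ by assumption, and $\overline H$ is finite over ${\mathbb P}^n$. So the given map extends to $\C\to\overline H$. Its composition with the rational map $\overline H\dashrightarrow\Mb_g$ also extends to $\C$, and Theorem \ref{T1} applies. $\square$

\medskip
For $N\geq g/2+1$ the space $H_{g,N}(1,\dots,1)$ dominates $\Mb_g$, so the coverings excluded in Corollary \ref{Hur} form a proper algebraic subset. Outside it, no family of coverings with varying conformal structure can have meromorphic symmetric functions of its canonical coordinates on the whole plane. In genus one, by contrast, the $j$-invariant of such a family can be an arbitrary meromorphic function after a rational substitution.

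\begin{remark}
{\rm The assumption that $g$ is large enters only through Proposition \ref{form} with $A=120$. We have not computed $g_0$, and the form $F$ is obtained by counting dimensions, so $Z$ is not explicit. Our argument leaves the conjectures open for $24\leq g<g_0$.}
\end{remark}

\end{document}
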